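\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\BB}{\mathbb B}

\title{Sharp maximal estimates for averages over ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sharp $L^p$ range for maximal averages over axis-parallel ellipsoids is now known, but ellipsoids in general position have been understood only in the plane. We consider the maximal operator in $\R^n$, $n\ge3$, over all centered ellipsoids that fill a fixed proportion of their axis-parallel bounding box. This family contains all ellipsoids of bounded eccentricity, in every orientation. We prove that the operator is bounded on $L^p$ if and only if $p>5/2$ when $n=3$, and if and only if $p>2$ when $n\ge4$. In the same range the averages are H\"older continuous in all $n(n+1)/2$ parameters, which yields multi-parameter variational inequalities. The proof combines a bilinear estimate for double tangencies with a count of pencils of quadrics that nearly contain a form of rank one.
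\end{abstract}

\maketitle

\section{Introduction}

The spherical maximal operator is bounded on $L^p(\R^n)$ exactly when $p>n/(n-1)$, by the theorems of Stein \cite{Ste} and Bourgain \cite{Bou}. The problem changes character when the supremum involves several parameters. Each new parameter allows the surfaces to touch to higher order, and Sobolev embedding in the parameters soon becomes too expensive.

Sharp results are available for a few families. For two-parameter averages over tori in $\R^3$, J.~Lee and S.~Lee \cite{LL} found the range $p>2$. With Zhang and Zhao \cite{LLZZ}, they strengthened the local estimates to two-parameter variational inequalities. For axis-parallel ellipsoids, Hickman and Zahl \cite{HZ} improved the earlier bounds of \cite{LLO2} to $p>2$ for $n\ge3$, which is optimal in $\R^3$. The sharp range $p>(n+1)/(n-1)$ for $n\ge4$ was recently obtained by Chen \cite{Che} and by J.~B.~Lee, S.~Lee and J.~Oh \cite{LLO3}.

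Ellipses with arbitrary axes were first considered by Erdo\u gan \cite{Erd}. J.~Lee, S.~Lee and S.~Oh \cite{LLO1} proved that the corresponding local maximal operator is bounded for $p>12$. The sharp planar range $p>4$ follows from the work of Zahl \cite{Zah}; see also \cite{CGY}. For $n\ge3$ we know of no result beyond the range $p>4$, which is inherited from the plane by slicing. The purpose of this paper is to determine the sharp range in all these dimensions.

\subsection{$L^p$ bounds}
Let $\mathbb P$ be the cone of positive definite $n\times n$ matrices. For $B\in\mathbb P$, let $\sigma_B$ be the image under $B^{1/2}$ of the normalized measure on $\mathbb S^{n-1}$, and set
\[
\cA f(x,B):=f*\sigma_B(x).
\]
Every ellipsoid centered at $x$ arises in this way. For $0<\kappa\le1$, define
\[
\mathbb E_\kappa:=\{B\in\mathbb P:\det B\ge\kappa B_{11}\cdots B_{nn}\},\qquad
\mathfrak M_\kappa f(x):=\sup_{B\in\mathbb E_\kappa}|\cA f(x,B)|.
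\]
Thus $\mathbb E_\kappa$ describes the ellipsoids that occupy a fixed proportion of their axis-parallel bounding box. The operator $\mathfrak M_1$ is the strong spherical maximal operator. Every family of ellipsoids with bounded eccentricity lies in some $\mathbb E_\kappa$. Some restriction of this kind is needed: the supremum over all of $\mathbb P$ controls averages over arbitrarily oriented boxes, so it is unbounded for every $p<\infty$. Put
\[
p_n:=\max\Big\{2,\frac{n+2}{n-1}\Big\}=
\begin{cases}5/2,&n=3,\\ 2,&n\ge4.\end{cases}
\]

\begin{thm}\label{thm-main}
Let $n\ge3$ and $0<\kappa<1$. Then $\mathfrak M_\kappa$ is bounded on $L^p(\R^n)$ if and only if $p>p_n$.
\end{thm}

The counterexamples use only matrices close to the identity. Hence $p>p_n$ is also the sharp range for ellipsoids of bounded eccentricity. Comparison with \cite{HZ,Che,LLO3} shows that the critical exponent jumps, in every dimension $n\geq3$, as soon as the axes are allowed to turn.

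\subsection{$L^p$--$L^q$ bounds and variation}
On compact sets of parameters we obtain a stronger conclusion.

\begin{thm}\label{thm-local}
Let $n\ge3$, and let $\BB\subset\mathbb P$ be compact. If $p_n<p<\infty$ and $p\le q<2p$, then there is $\gamma>0$ such that
\begin{equation}\label{eq-holder}
\big\|\,\|\cA f(x,\cdot)\|_{C^\gamma(\BB)}\big\|_{L^q_x(\R^n)}\lesssim\|f\|_{L^p(\R^n)}.
\end{equation}
Conversely, suppose that $\BB$ has nonempty interior and that $f\mapsto\sup_{B\in\BB}|\cA f(\cdot,B)|$ is bounded from $L^p$ to $L^q$. Then $p>p_n$ and $(n-1)(1+1/q)\ge(n+3)/p$.
\end{thm}

In particular, when $n=3$ the bound $q<2p$ is optimal in the limit $p\to5/2$.

For a function $F$ on $[0,1]^k$ and an axis-parallel rectangle $R$, let $F(R)$ be the alternating sum of $F$ over the vertices of $R$. On each face of the cube of positive dimension, including the cube itself, take the supremum of $(\sum|F(R_i)|^r)^{1/r}$ over families of nonoverlapping rectangles in that face. Let $[F]_{r,k}$ be the sum of these suprema and $|F(0)|$. For $k=2$ this dominates the variation norm introduced in \cite{LLZZ}. Since $|F(R)|\lesssim\|F\|_{C^\gamma}|R|^{\gamma/k}$, and similarly on the faces, we have $[F]_{r,k}\lesssim\|F\|_{C^\gamma}$ for $r\ge k/\gamma$. This gives the following consequence.

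\begin{cor}\label{cor-var}
Let $n\geq3$, $p_n<p<\infty$ and $p\le q<2p$, and let $B:[0,1]^k\to\mathbb P$ be Lipschitz. For all sufficiently large $r$, the operator $f\mapsto[\cA f(x,B(\cdot))]_{r,k}$ is bounded from $L^p(\R^n)$ to $L^q(\R^n)$.
\end{cor}

\subsection{Further directions}
We do not determine the best $\gamma$ in \eqref{eq-holder}, the best $r$ in Corollary~\ref{cor-var}, or the full $L^p$--$L^q$ range. These questions appear to require the exact rate of decay in the frequency parameter, whereas our argument gives only some positive rate. It would also be interesting to treat linear images of other convex hypersurfaces, for which the algebra of quadrics is not available.

\subsection{Key ingredients of the proofs}
As in \cite{Zah,HZ}, we prove an estimate with an $\epsilon$-loss at the critical exponent and interpolate it with an estimate that gains a power for large $p$. The gain is deduced from \cite{LLO1}. The estimate at the critical exponent is the main contribution of this paper, and it has two parts.

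\subsubsection*{Double tangencies}
Consider frequencies of size $\lambda$. The $TT^*$ kernel of the linearized maximal operator detects tangencies between two ellipsoids. In $\R^3$, ellipsoids with arbitrary centers can all osculate at one point, so the linear $L^2$ estimate loses a power of $\lambda$. We therefore apply $TT^*$ to a product of two pieces with separated normal directions. The resulting kernel is negligible unless the ellipsoids are tangent at two separated points.

In that case a single quadratic form is the Hessian at both points. The kernel can be large only if this form is close to having rank one, which corresponds to tangency along an entire hyperplane section. A Lorentz transformation gives the same conclusion for nearby directions, with the optimal dependence on their distance.

\subsubsection*{Pencils of rank one}
One ellipsoid can be tangent along hyperplane sections to all the others, so Schur's test does not bound the remaining kernel $\cK_\delta$. We show that the common neighbors of two ellipsoids lie near a few curves. The thickness of this neighborhood is governed by $\cK_\delta$ itself. Consequently, the norm of $\cK_\delta$ is bounded by a logarithmic factor times its own square root.

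Counting common neighbors in tangency problems goes back to Marstrand \cite{Mar} and Kolasa--Wolff \cite{KW}. Bilinear reductions originate in \cite{TVV} and were applied to the circular maximal function in \cite{Lee}. We use the version of Bourgain and Guth \cite{BG}.

\subsection{Organization of the paper}
Section~\ref{sec-pre} establishes decay for large $p$ and linearizes the problem. Section~\ref{sec-rank} treats pencils of rank one, and Section~\ref{sec-bil} proves the bilinear estimate. The sufficient parts of both theorems are proved in Section~\ref{sec-sum}, and the necessary parts in Section~\ref{sec-nec}.

\subsection{Notation}
\begin{itemize}
\item We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Constants may depend on the dimension, the exponents, the compact set $\BB$, and $\epsilon>0$. All operators are initially defined on Schwartz functions.
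\item The operators $P_\lambda$, $\lambda=1,2,4,\dots$, are smooth Littlewood--Paley projections, and $P_1$ contains the low frequencies.
\item Quadratic forms are identified with symmetric matrices and with the associated bilinear forms. The singular values of $R$ are $\|R\|=s_1(R)\ge s_2(R)\ge\cdots$. Thus $s_2(R)$ is the distance from $R$ to the forms of rank at most one, and $s_1(R)s_2(R)=\|\wedge^2R\|$.
\end{itemize}

\section{Analytic preliminaries}\label{sec-pre}

Fix a compact set $\BB\subset\mathbb P$. For a smooth function $w$, let
\[
\cM_wf:=\sup_{B\in\BB}|f*(w\sigma_B)|,\qquad \cM:=\cM_1 .
\]
Our goal is the estimate
\begin{equation}\label{eq-decay}
\|\cM P_\lambda f\|_q\lesssim\lambda^{-\gamma}\|f\|_p\quad\text{for some }0<\gamma\le1.
\end{equation}
For bounded $\lambda$ and $p\le q$ it follows from Young's inequality.

\subsection{Smooth weights}
Norms of $w$ are taken over a fixed ball whose interior contains the supports of all $\sigma_B$, $B\in\BB$.

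\begin{lem}\label{lem-weight}
Let $n\ge2$ and $p\le q$, and suppose that \eqref{eq-decay} holds. If $\Lambda\geq0$ and $\widehat f$ vanishes on $\{|\xi|<\Lambda\}$, then
\[
\|\cM_wf\|_q\lesssim\|w\|_{C^{n+3}}(1+\Lambda)^{-\gamma}\|f\|_p.
\]
\end{lem}

\begin{proof}
For $w=1$, sum \eqref{eq-decay} over $\lambda\gtrsim\Lambda$. In general, cut off $w$ and expand it in a Fourier series $\sum_m c_me^{im\cdot z/L}$, where $L\ge1$ is fixed and $|c_m|\lesssim\|w\|_{C^{n+3}}(1+|m|)^{-n-3}$. The $m$-th term gives $\cM$ applied to a modulation of $f$, whose Fourier transform vanishes for $|\xi|<\Lambda-|m|/L$. Its norm is $O((1+|m|)(1+\Lambda)^{-\gamma}\|f\|_p)$, and the sum in $m$ converges.
\end{proof}

\subsection{Decay for large exponents}
We use the following planar estimate.

\begin{thm}[\cite{LLO1}; see also \cite{CGY}]\label{thm-plane}
Let $n=2$, and let $\BB\subset\mathbb P$ be compact. There are $2<p_0<\infty$ and $\gamma>0$ such that \eqref{eq-decay} holds with $p=q=p_0$.
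\end{thm}

This is the frequency-localized form of the elliptic maximal theorem. For large $p$, the three-parameter local smoothing estimate of \cite{LLO1} gains $4/p-\epsilon$ derivatives on compact sets of noncircular ellipses, while Sobolev embedding in the parameters costs $3/p$. Circles are not exceptional, since a linear change of variables makes any small family of ellipses noncircular.

\begin{lem}\label{lem-large}
The conclusion of Theorem~\ref{thm-plane} holds in every dimension $n\ge3$.
\end{lem}

\begin{proof}
Let $d\Pi$ be the invariant probability measure on two-dimensional subspaces of $\R^n$. Polar coordinates give $\int_{\R^n}F=c_n\iint_\Pi F(z)|z|^{n-2}\,dz\,d\Pi$. Since $\sigma_B$ is a multiple of $\delta(\langle B^{-1}z,z\rangle-1)\,dz$, it follows that
\[
\cA f(x,B)=\int c(B,\Pi)\int_\Pi f(x-z)|z|^{n-2}\,d\sigma_{B,\Pi}(z)\,d\Pi .
\]
Here $c(B,\Pi)\approx1$, and $\sigma_{B,\Pi}$ is the planar measure attached to the section of the ellipsoid by $\Pi$. These sections form a compact family of ellipses, near which $|z|^{n-2}$ is smooth.

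Let $P^\Pi$ be a smooth projection to the frequencies $|\xi_\Pi|\lesssim\lambda^{1/2}$, where $\xi_\Pi$ is the component of $\xi$ in $\Pi$. Apply Theorem~\ref{thm-plane} and Lemma~\ref{lem-weight} on each translate of $\Pi$. This yields
\[
\|\cM P_\lambda f\|_{p_0}\lesssim\lambda^{-\gamma/2}\|f\|_{p_0}+\int\|P^\Pi P_\lambda f\|_{p_0}\,d\Pi .
\]
If $|\xi|\approx\lambda$, the planes with $|\xi_\Pi|\lesssim\lambda^{1/2}$ have measure $O(\lambda^{-1})$. Hence $f\mapsto P^\Pi P_\lambda f$ maps $L^2$ into $L^2(dx\,d\Pi)$ with norm $O(\lambda^{-1/2})$. It is also bounded on $L^\infty$. By interpolation, the last integral is $O(\lambda^{-1/p_0}\|f\|_{p_0})$.
\end{proof}

\subsection{Linearization and dual quadrics}\label{subsec-lin}
From now on $n\ge3$. The estimate at the critical exponent reads as follows.

\begin{prop}\label{prop-crit}
If $p_n\le p\le\infty$ and $p\le q\le2p$, then $\|\cM P_\lambda f\|_q\lesssim\lambda^\epsilon\|f\|_p$ for every $\epsilon>0$.
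\end{prop}

The case $p=\infty$ is trivial, and we may take $\lambda$ large. Fix a small constant $c_0>0$. By a finite covering and linear changes of variables, we may assume that $\|B-I\|\le c_0$ on $\BB$. The kernel of $\cA P_\lambda$ decays rapidly outside a fixed ball. By translation invariance and H\"older's inequality, it therefore suffices to estimate the $L^{2p}$ norm on $X:=\{|x|\le c_0\}$.

Choose a measurable map $B:X\to\BB$, and set
\[
h_x(\xi):=x\cdot\xi+\langle B(x)\xi,\xi\rangle^{1/2}.
\]
The Fourier transform of the spherical measure is a sum of two terms $e^{\pm i|\xi|}b_\pm(\xi)$, with symbols of order $-(n-1)/2$. The two signs are related by complex conjugation. Thus Proposition~\ref{prop-crit} reduces to
\begin{equation}\label{eq-T}
\|Tf\|_{L^{2p}(X)}\lesssim\lambda^\epsilon\|f\|_p,\qquad
Tf(x):=\lambda^{-\frac{n-1}2}\int e^{ih_x(\xi)}a(x,\xi)\widehat f(\xi)\,d\xi .
\end{equation}
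Here $a$ is supported where $|\xi|\approx\lambda$, and $|\partial_\xi^\alpha a|\lesssim\lambda^{-|\alpha|}$. All bounds below are uniform in the map $B$.

The graph of $h_x$ is the forward null cone of the quadratic form
\[
Q_x(\xi,s):=(s-x\cdot\xi)^2-\langle B(x)\xi,\xi\rangle,\qquad(\xi,s)\in\R^{n+1}.
\]
These forms lie within $O(c_0)$ of $s^2-|\xi|^2$. We have $x=\Phi(Q_x)$, where $\Phi(Q)_i:=-Q(e_i,e_{n+1})/Q(e_{n+1},e_{n+1})$. The map $\Phi$ is homogeneous of degree zero and Lipschitz near these forms. Define
\[
d(x,x'):=\|Q_x-Q_{x'}\|,\qquad S(x,x'):=\inf_{t\in\R}s_2(Q_x-tQ_{x'}),
\]
so that $S\le d\lesssim c_0$. The coefficient of $s^2$ in $Q_x-tQ_{x'}$ is $1-t$, and so $|1-t|\le\|Q_x-tQ_{x'}\|$. Consequently, for every $t$,
\begin{equation}\label{eq-pencil}
s_1(Q_x-tQ_{x'})\gtrsim d(x,x'),\qquad s_2(Q_x-tQ_{x'})\ge S(x,x').
\end{equation}

\section{Pencils of rank one}\label{sec-rank}

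For $0<\delta<c_0$, let
\[
\cK_\delta(x,x'):=\frac1{(d(x,x')+\delta)(S(x,x')+\delta)}.
\]
We use the same letter for a kernel and its integral operator on $L^2(X)$.

\begin{prop}\label{prop-rank}
We have $\|\cK_\delta\|_{L^2(X)\to L^2(X)}\lesssim(\log\frac1\delta)^4$.
\end{prop}

\subsection{Sums of two squares}
The representations of a form of rank two as a signed sum of two squares lie on a curve. We need a stable version of this fact.

\begin{lem}\label{lem-squares}
Let $R$ be a real quadratic form on $\R^{n+1}$, let $0<\eta\le D$, and put
\[
\vartheta:=\eta\,(s_1(R)+\eta)^{-1/2}(s_2(R)+\eta)^{-1/2}.
\]
Let $\mathcal L$ be the set of real linear forms $\ell$ for which there is a real linear form $\ell^*$ with $|\ell|^2,|\ell^*|^2\le D$ and $\|R\pm\ell^2\pm(\ell^*)^2\|\le\eta$ for some choice of signs. Then $\mathcal L$ is covered by $O(1/\vartheta)$ balls of radius $\vartheta\sqrt D$.
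\end{lem}

\begin{proof}
Write $s_i=s_i(R)$. We may assume that $\vartheta$ is small, so that $\eta/s_1\lesssim\vartheta$ is small. Fix the signs. After replacing $R$ by $-R$ if necessary,
\[
R=\ell_+\ell_-+O(\eta),\qquad\ell_\pm:=\ell\pm\iota\ell^*,
\]
where $\iota\in\{1,i\}$ is fixed. Choose one such representation $R=m_+m_-+O(\eta)$. For complex linear forms, $\|uv\|\approx|u||v|$. Hence $|\ell_+||\ell_-|\approx|m_+||m_-|\approx s_1$.

Let $\theta$ be the angle between the complex lines spanned by $m_+$ and $m_-$. Unit vectors on these lines can be written as $u\pm v$ with $|v|\lesssim\theta$, and their product is $u^2-v^2$. Therefore
\begin{equation}\label{eq-s2}
s_2\lesssim s_1\theta^2+\eta .
\end{equation}
Restricting $m_+m_-=\ell_+\ell_-+O(\eta)$ to the complex kernel of $\ell_+$ gives
\[
\angle(\ell_+,m_+)\,\angle(\ell_+,m_-)\lesssim\eta/s_1 .
\]
The larger of these angles is at least $\theta/2$. The smaller is therefore
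\[
\lesssim\min\{\eta/(s_1\theta),(\eta/s_1)^{1/2}\}\lesssim\vartheta,
\]
by \eqref{eq-s2}. Interchanging $m_+$ and $m_-$ if necessary, we obtain $\ell_+=zm_++O(\vartheta|\ell_+|)$, where $z$ is real if $\iota=1$. Note that $|z^{-1}m_-|\approx|\ell_-|$. The identity
\[
\ell_+(\ell_--z^{-1}m_-)=(\ell_+\ell_--m_+m_-)-(\ell_+-zm_+)z^{-1}m_-
\]
then gives $\ell_-=z^{-1}m_-+O(\vartheta|\ell_-|)$. Thus
\[
2\ell=zm_++z^{-1}m_-+O(\vartheta\sqrt D),\qquad|zm_+|,\ |z^{-1}m_-|\lesssim\sqrt D .
\]
If $\iota=1$, the main term lies on two arcs of length $O(\sqrt D)$. If $\iota=i$, then $\ell_-=\overline{\ell_+}$ and $m_-=\overline{m_+}$. Comparing the two formulas for $\ell_-$ shows that $|z|=1+O(\vartheta)$. We may then replace $z$ by $z/|z|$, and the main term again lies on a curve of length $O(\sqrt D)$.
\end{proof}

\subsection{Common neighbors}
For $\delta\le\eta\le D\lesssim c_0$, let $G_{D,\eta}(x,x')$ be the characteristic function of the set where $d(x,x')\le D$ and $S(x,x')\le\eta$.

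\begin{lem}\label{lem-common}
For all $x',x''\in X$,
\[
\int_XG_{D,\eta}(x,x')G_{D,\eta}(x,x'')\,dx\lesssim D^2\eta^2\,\cK_\delta(x',x'').
\]
\end{lem}

\begin{proof}
Suppose that the integrand is nonzero at $x$. There is $t'$ with $s_2(Q_x-t'Q_{x'})\le2\eta$. Since $s_2(Q_{x'})\approx1$, this forces $|1-t'|\lesssim D$. Hence $t'\approx1$ and
\begin{equation}\label{eq-neighbor}
Q_x/t'=Q_{x'}\pm\ell^2+O(\eta),\qquad|\ell|^2\lesssim D.
\end{equation}
Subtracting the corresponding formula for $x''$, we find $t\approx1$ and $\ell^*$ with $|\ell^*|^2\lesssim D$ such that
\begin{equation}\label{eq-Rt}
R_t:=tQ_{x''}-Q_{x'}=\pm\ell^2\pm(\ell^*)^2+O(\eta).
\end{equation}

We claim that the values of $t$ for which such a representation exists lie in $O(1)$ intervals of length $O(\eta)$. The common kernel of $\ell$ and $\ell^*$ has dimension at least $n-1\ge2$. It thus contains a unit vector $w$ with last coordinate zero. This vector satisfies $|R_tw|\lesssim\eta$ and $Q_{x''}(w)\le-1/2$. For two values $t_1,t_2$ and the associated vectors,
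\[
(t_1-t_2)Q_{x''}(w_1,w_2)=R_{t_1}(w_1,w_2)-R_{t_2}(w_1,w_2)=O(\eta).
\]
If there were $n+2$ values separated by a large multiple of $\eta$, the matrix $(Q_{x''}(w_i,w_j))$ would be diagonally dominant. Its rank is at most $n+1$, so the claim follows.

We may therefore regard $t$ as fixed in \eqref{eq-Rt}. Apply Lemma~\ref{lem-squares} to $R_t$, with $D$ and $\eta$ enlarged by a constant factor. By \eqref{eq-pencil} and the bound $\|R_t\|\lesssim D$,
\[
\eta/D\lesssim\vartheta\le1,\qquad\vartheta^2\lesssim\eta^2\cK_\delta(x',x'').
\]
The possible forms $\ell^2$ lie in $O(1/\vartheta)$ balls of radius $O(D\vartheta)$. By \eqref{eq-neighbor}, the same holds for the points $x=\Phi(Q_x/t')$. Their measure is thus $O(D^n\vartheta^{n-1})$. Since $n\ge3$, this is $O(D^2\vartheta^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-rank}]
Let $N$ be the norm of $\cK_\delta$, which is finite because the kernel is bounded. Lemma~\ref{lem-common} bounds the kernel of $G_{D,\eta}^*G_{D,\eta}$ pointwise, so $\|G_{D,\eta}\|\lesssim D\eta N^{1/2}$. On the other hand,
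\[
\cK_\delta\lesssim\sum_{\delta\le\eta\le D\lesssim c_0}(D\eta)^{-1}G_{D,\eta},
\]
where $D$ and $\eta$ are dyadic. Hence $N\lesssim(\log\frac1\delta)^2N^{1/2}$.
\end{proof}

\section{Bilinear estimates}\label{sec-bil}

\subsection{An oscillatory estimate at two points}
Write $z=(z_0,v,z_\infty)\in\R\times\R^{n-1}\times\R$, and let $Q_\circ(z):=z_0z_\infty-|v|^2$. For a real quadratic form $M$ in $z$, set
\[
q(v):=M(1,v,|v|^2),\qquad q^*(v):=M(|v|^2,v,1),\qquad
\Delta(M):=\inf_t\|\wedge^2(M-tQ_\circ)\|.
\]
The polynomials $q$ and $q^*$ describe $M$ near two different rays of the cone $Q_\circ=0$. Consider
\[
I:=\iint e^{irq(v)}b(r,v)\,dv\,dr,\qquad I^*:=\iint e^{irq^*(v)}b^*(r,v)\,dv\,dr .
\]

\begin{lem}\label{lem-osc}
There is $c=c(n)>0$ with the following property. If $b,b^*$ range over a bounded subset of $C_c^\infty((0,\infty)\times\{|v|<c\})$, then for every $\epsilon>0$,
\[
|II^*|\lesssim\frac{(1+\|M\|)^\epsilon}{1+\Delta(M)}.
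\]
\end{lem}

\begin{proof}
Subtracting a multiple of $Q_\circ$ changes neither $q$, $q^*$ nor $\Delta(M)$. We may thus assume that
\[
M=H(v)+z_0\,\alpha\cdot v+z_\infty\,\alpha^*\cdot v+\beta z_0^2+\beta^*z_\infty^2,
\]
and, after a rotation, that $H$ is diagonal with $|H_{11}|=\|H\|$. Put $D_1:=\|M\|$. Since $\Delta(M)\le D_1^2$, we may assume that $D_1\ge2$.

On the support of $b$ we have $q=\beta+O(cD_1)$ and $\nabla q=\alpha+O(cD_1)$. If $|\alpha|+|\beta|\ge c^{1/2}D_1$, integration by parts gives $I=O(D_1^{-N})$ for every $N$, and we are done. The same applies to $I^*$. So we assume that $|\alpha|,|\beta|,|\alpha^*|,|\beta^*|\le c^{1/2}D_1$. Then $|H_{11}|\approx D_1$, and $|\partial_1^2q|\approx D_1$ for $|v|\le c$. Integration by parts in $r$ and the sublevel set estimate in $v_1$ give
\begin{equation}\label{eq-sublevel}
|I|\lesssim\int_{|v|\le c}(1+|q(v)|)^{-2}\,dv\lesssim D_1^{-1/2},
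\end{equation}
and likewise for $I^*$.

Next we split off a square. The equation $2t(H_{11}+t)=-\alpha_1\alpha_1^*$ has a real root with $|t|\lesssim cD_1$. Put $h:=H_{11}+t$ and $v=(v_1,v')$. Completing the square in $v_1$, we obtain
\[
M-tQ_\circ=h\ell^2+\widetilde M,\qquad\ell:=v_1+\frac{\alpha_1z_0+\alpha_1^*z_\infty}{2h},
\]
where
\[
\widetilde M=\widetilde H(v')+z_0\,\tilde\alpha\cdot v'+z_\infty\,\tilde\alpha^*\cdot v'+\tilde\beta z_0^2+\tilde\beta^*z_\infty^2
\]
and $\widetilde H$ is diagonal. The choice of $t$ removes the term $z_0z_\infty$. Let $D_2:=\|\widetilde M\|\lesssim D_1$. Then $\Delta(M)\lesssim D_1D_2$. If $D_2\le D_1^\epsilon$, the lemma follows from \eqref{eq-sublevel}. Assume that $D_2>D_1^\epsilon$.

We use $(u,v')$ as coordinates, where $u:=\ell(1,v,|v|^2)$. The ball $|v|\le c$ is contained in a rectangle in these coordinates on which $|v|\lesssim c$. On that rectangle,
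\begin{equation}\label{eq-normal}
q=hu^2+g,\qquad g=\tilde\beta+\tilde\alpha\cdot v'+\widetilde H(v')+E,
\end{equation}
with $E:=|v|^2\tilde\alpha^*\cdot v'+\tilde\beta^*|v|^4$. All derivatives of $g$ are $O(D_2)$, and $\|E\|_{C^2}\lesssim cD_2$.

Suppose that $|\tilde\alpha|+|\tilde\beta|\ge c^{1/2}D_2$. Substitute $w=r^{1/2}u$, so that the phase becomes $hw^2+rg(r^{-1/2}w,v')$. For fixed $w$, its derivatives in $r$ and $v'$ are
\[
g-\tfrac12u\,\partial_ug=\tilde\beta+O(cD_2),\qquad r\nabla_{v'}g=r(\tilde\alpha+O(cD_2)).
\]
Its higher derivatives in $(r,v')$ are $O(D_2)$. Integration by parts in these variables gives $I=O(D_2^{-N})=O(D_1^{-\epsilon N})$, which suffices. The same argument applies to $I^*$ if $|\tilde\alpha^*|+|\tilde\beta^*|\ge c^{1/2}D_2$.

In the remaining case $\|\widetilde H\|\approx D_2$, say $|\widetilde H_{22}|\approx D_2$. Fix $v_3,\dots,v_{n-1}$, and regard $q$ as a function $F$ of $(D_1^{1/2}u,D_2^{1/2}v_2)$. By \eqref{eq-normal}, the Hessian of $F$ is within $O(c)$ of a fixed diagonal matrix whose diagonal entries have modulus $\approx1$. Hence $\nabla F$ is bi-Lipschitz on the rectangle, and the set where $|\nabla F|\le2^k$ has diameter $O(2^k)$.

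Where $|\nabla F|\approx2^k\geq1$, one partial derivative has size $\gtrsim2^k$, and it is monotone in its own variable. Integrating first in that variable, we see that this region contributes $O(1)$ to $\iint(1+|F|)^{-2}$. So does the region $|\nabla F|\le1$. Since $|\nabla F|\lesssim D_1^{1/2}$, the first inequality in \eqref{eq-sublevel} yields
\[
|I|\lesssim(D_1D_2)^{-1/2}\log D_1 .
\]
The same bound holds for $I^*$, and the lemma follows.
\end{proof}

\subsection{The kernel for two separated caps}
A \emph{cutoff of radius $\rho$ and center $\omega\in\mathbb S^{n-1}$} is a function $\chi$, homogeneous of degree zero, which on the unit sphere is supported within distance $\rho$ of $\omega$ and satisfies $|\partial^\alpha\chi|\lesssim\rho^{-|\alpha|}$. Let $T_\chi$ be the operator in \eqref{eq-T} with amplitude $a\chi$. Up to a constant, the kernel of $T_\chi T_\chi^*$ is
\[
K_\chi(x,x')=\lambda^{1-n}\int e^{i(h_x-h_{x'})(\xi)}a(x,\xi)\overline{a(x',\xi)}\,|\chi(\xi)|^2\,d\xi .
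\]
Fix a large constant $C_*=C_*(n)$ and a much larger constant $K$. Two cutoffs of radius $\rho\le K^{-2}$ are called \emph{separated} if their centers satisfy $C_*\rho\le|\omega-\omega'|\le4K\rho$. In the rest of this section constants may depend on $K$.

\begin{lem}\label{lem-kernel}
If $\chi,\chi'$ are separated cutoffs of radius $\rho$, then
\[
|K_\chi(x,x')K_{\chi'}(x,x')|\lesssim\lambda^\epsilon\rho^{2(n-4)}\cK_{\lambda^{-2}}(x,x').
\]
\end{lem}

\begin{proof}
Fix $x,x'$, and let $\zeta=(\xi,h_{x'}(\xi))$. Factoring $Q_x$ gives
\begin{equation}\label{eq-factor}
h_x(\xi)-h_{x'}(\xi)=-\frac{Q_x(\zeta)}{m(\xi)},\qquad m(\xi):=h_{x'}(\xi)+h_x(\xi)-2x\cdot\xi .
\end{equation}
The function $m$ is smooth and homogeneous of degree one, and $m(\xi)\approx|\xi|$.

Choose a linear map $L_0$ with $\|L_0^{\pm1}\|\lesssim1$ and $Q_{x'}\circ L_0=Q_\circ$, which sends $(1,0,0)$ to the ray through $(\omega,h_{x'}(\omega))$. Near this ray, the cone consists of the positive multiples of $L_0(1,u,|u|^2)$. Here $u\in\R^{n-1}$ is a smooth coordinate for the direction of $\xi$, with uniform bounds. The center $\omega'$ corresponds to $u=\varsigma e$, where $|e|=1$ and $\varsigma\approx|\omega-\omega'|$. Define
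\begin{align*}
L_1(z_0,v,z_\infty)&:=(\varsigma^{-1}z_0,\,v,\,\varsigma z_\infty),\\
L_2(z_0,v,z_\infty)&:=(z_0+2e\cdot v+z_\infty,\,v+z_\infty e,\,z_\infty),
\end{align*}
and $L:=L_0L_1L_2$. Both $L_1$ and $L_2$ preserve $Q_\circ$, so $Q_{x'}\circ L=Q_\circ$. Moreover, $\|L\|\lesssim\varsigma^{-1}$ and $\|\wedge^2L^{-1}\|\lesssim\varsigma^{-1}$. The latter bound implies
\begin{equation}\label{eq-boost}
\|\wedge^2(R\circ L)\|\gtrsim\varsigma^2\|\wedge^2R\|
\end{equation}
for every quadratic form $R$.

In $K_\chi$ we substitute $\zeta=\lambda\varsigma rL(1,v,|v|^2)$, and in $K_{\chi'}$ we substitute $\zeta=\lambda\varsigma rL(|v|^2,v,1)$. These substitutions correspond, respectively, to
\[
u=\varsigma\,\frac{v+|v|^2e}{|v+e|^2}\qquad\text{and}\qquad u=\varsigma\,\frac{v+e}{|v+e|^2}.
\]
In both cases the amplitude is supported where $r\approx1$ and $|v|<c$, provided that $C_*$ is large in terms of the constant $c$ of Lemma~\ref{lem-osc}. Its derivatives in $(r,v)$ are bounded. The Jacobian is $\lambda^n\varsigma^{n-1}$ times a smooth bounded factor.

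We also have $m(\xi)=\lambda rm_1(v)$ with $m_1$ smooth and $m_1\approx1$. Replace $r/m_1(v)$ by $r$. By \eqref{eq-factor}, the two kernels become $\lambda\varsigma^{n-1}I$ and $\lambda\varsigma^{n-1}I^*$, for the same form
\[
M:=-\lambda\varsigma^2\,Q_x\circ L .
\]
Here $\|M\|\lesssim\lambda$. By \eqref{eq-boost} and \eqref{eq-pencil}, $\Delta(M)\gtrsim\lambda^2\varsigma^6\,d(x,x')S(x,x')$. Lemma~\ref{lem-osc} now gives
\[
|K_\chi K_{\chi'}|\lesssim\frac{\lambda^{2+\epsilon}\varsigma^{2(n-1)}}{1+\lambda^2\varsigma^6dS}
\lesssim\frac{\lambda^\epsilon\rho^{2(n-4)}}{\lambda^{-2}+dS}.
\]
This proves the lemma, since $(d+\delta)(S+\delta)\lesssim dS+\delta$.
\end{proof}

\begin{prop}\label{prop-bil}
Let $\chi,\chi'$ be cutoffs of radius $\rho\ge\lambda^{-1/2}$. Suppose that they are separated, or that $\rho\le K\lambda^{-1/2}$. Then, for $2\le p\le\infty$,
\begin{equation}\label{eq-bil}
\|T_\chi f\,T_{\chi'}g\|_{L^p(X)}\lesssim\lambda^\epsilon\rho^{2(n-1-\frac{n+2}p)}\|f\|_p\|g\|_p .
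\end{equation}
\end{prop}

\begin{proof}
By bilinear interpolation it suffices to treat $p=2$ and $p=\infty$.

The product on the left is a linear operator applied to $f\otimes g\in L^2(\R^{2n})$. Its $TT^*$ kernel is a constant multiple of $K_\chi K_{\chi'}$. For separated cutoffs, Lemma~\ref{lem-kernel} and Proposition~\ref{prop-rank} bound its norm by $C\lambda^\epsilon\rho^{n-4}$. This is \eqref{eq-bil} for $p=2$. If $\rho\le K\lambda^{-1/2}$, the trivial bound $|K_\chi|\lesssim\lambda\rho^{n-1}\lesssim\rho^{n-3}$ gives the same conclusion.

For $p=\infty$, split $\chi$ into $O((\rho^2\lambda)^{(n-1)/2})$ cutoffs of radius $\lambda^{-1/2}$, as in \cite{SSS}. On each sector, $h_x$ differs from a linear function by a term with bounded derivatives at the scale of the sector. Each piece therefore has a kernel of $L^1$ norm $O(\lambda^{-(n-1)/2})$. Hence $\|T_\chi f\|_\infty\lesssim\rho^{n-1}\|f\|_\infty$.
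\end{proof}

The exponent of $\rho$ in \eqref{eq-bil} is nonnegative precisely when $p\ge(n+2)/(n-1)$.

\section{Interpolation and dyadic summation}\label{sec-sum}

\subsection{The critical estimate}

\begin{proof}[Proof of Proposition~\ref{prop-crit}]
We prove \eqref{eq-T} for $p_n\le p<\infty$. Choose $J$ with $\lambda^{-1/2}\le K^{-J}<K\lambda^{-1/2}$. For $1\le j\le J$, let $\{\psi_{j,\omega}\}_\omega$ be a partition of unity by nonnegative cutoffs of radius $K^{-j}$, whose centers are $\gtrsim K^{-j}$ apart.

A \emph{chain of length $j$} is a sequence $\tau=(\omega_1,\dots,\omega_j)$ such that $\chi_\tau:=\prod_{i\le j}\psi_{i,\omega_i}$ is not identically zero. By Leibniz's rule, $\chi_\tau$ is a cutoff of radius $K^{-j}$ and center $\omega_j$, with bounds independent of $j$. Write $T_\tau:=T_{\chi_\tau}$. For $j<J$, the operator $T_\tau$ is the sum of the $O(K^{n-1})$ operators $T_{\tau'}$, where $\tau'$ extends $\tau$ by one term.

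At a given point $x$, select the extension $\tau'$ for which $|T_{\tau'}f(x)|$ is largest. At most $C_1$ extensions are not separated from it, where $C_1$ is independent of $K$. Every other extension $\tau''$ satisfies $|T_{\tau''}f|\le|T_{\tau'}f\,T_{\tau''}f|^{1/2}$ at $x$. Iterating this observation, we get
\begin{equation}\label{eq-broad}
|Tf(x)|\lesssim_KC_1^J\sum_{j=2}^J\max_{(\tau,\tau')\in\mathcal P_j}|T_\tau f(x)\,T_{\tau'}f(x)|^{1/2}.
\end{equation}
Here $\mathcal P_j$ consists of the separated pairs of chains of length $j$, and $\mathcal P_J$ also contains the pairs $(\tau,\tau)$.

Let $f_\tau$ be the projection of $f$ to a smooth enlargement of the sector $\{|\xi|\approx\lambda\}\cap\operatorname{supp}\psi_{j,\omega_j}$, so that $T_\tau f=T_\tau f_\tau$. These projections are uniformly bounded on $L^\infty$ and almost orthogonal on $L^2$. At most $C_2^j$ chains have a given last term, with $C_2$ independent of $K$. Interpolation thus gives $\sum_\tau\|f_\tau\|_p^p\lesssim C_2^j\|f\|_p^p$, where the sum is over chains of length $j$.

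Since $p\ge p_n$, Proposition~\ref{prop-bil} bounds the $2p$-th power of the $L^{2p}(X)$ norm of the $j$-th term in \eqref{eq-broad} by
\[
\sum_{(\tau,\tau')\in\mathcal P_j}\|T_\tau f_\tau\,T_{\tau'}f_{\tau'}\|_{L^p(X)}^p
\lesssim_K\lambda^{p\epsilon}\Big(\sum_\tau\|f_\tau\|_p^p\Big)^2
\lesssim_K\lambda^{p\epsilon}C_2^{2J}\|f\|_p^{2p}.
\]
Finally, $J(C_1C_2)^J\lesssim\lambda^\epsilon$ if $K$ is large in terms of $\epsilon$. This proves \eqref{eq-T}.
\end{proof}

\subsection{Local bounds}

\begin{proof}[Proof of the sufficient part of Theorem~\ref{thm-local}]
Proposition~\ref{prop-crit} gives the bound $\lambda^\epsilon$ on the closed triangle with vertices
\[
(0,0),\qquad(1/p_n,1/p_n),\qquad(1/p_n,1/(2p_n))
\]
in the $(1/p,1/q)$-plane. Lemma~\ref{lem-large} gives a negative power of $\lambda$ at $(1/p_0,1/p_0)$. By interpolation with $L^\infty$, we may assume that $p_0>p_n$. Each point with $p_n<p<\infty$ and $p\le q<2p$ is a convex combination of $(1/p_0,1/p_0)$, with positive weight, and a point of the triangle. Hence \eqref{eq-decay} holds at all these points.

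Enlarge $\BB$ to a compact convex set. For any derivative $\partial$ in $B$,
\[
\partial\cA f(x,B)=-\int\nabla f(x-z)\cdot(\partial B^{1/2})B^{-1/2}z\,d\sigma_B(z).
\]
Lemma~\ref{lem-weight}, with the weights $w(z)=z_i$, therefore shows that $\sup_B|\nabla_B\cA P_\lambda f|$ has $L^q$ norm $O(\lambda^{1-\gamma}\|f\|_p)$. We combine this with \eqref{eq-decay} and the inequality
\[
\|F\|_{C^{\gamma/2}}\lesssim\lambda^{\gamma/2}\|F\|_\infty+\lambda^{\gamma/2-1}\|\nabla F\|_\infty .
\]
Summing in $\lambda$ gives \eqref{eq-holder} with exponent $\gamma/2$.
\end{proof}

\subsection{Global bounds}
The passage to independent dilations of the coordinates follows the usual Littlewood--Paley scheme; compare \cite{RS,LLO2}.

\begin{proof}[Proof of the sufficient part of Theorem~\ref{thm-main}]
We may assume that $p_n<p<\infty$. For $k\in\mathbb Z^n$, let $D_k:=\operatorname{diag}(2^{k_1},\dots,2^{k_n})$. Every matrix in $\mathbb E_\kappa$ has the form $D_kBD_k$, where $B$ belongs to the compact set
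\[
\BB:=\{B\in\mathbb E_\kappa:1\le B_{ii}\le4\text{ for all }i\}.
\]
The corresponding average is $\int f(x-D_kz)\,d\sigma_B(z)$.

For each $k$, decompose $f$ in every coordinate into the part $|2^{k_i}\xi_i|\lesssim1$ and the parts $|2^{k_i}\xi_i|\approx2^{j_i}$, $j_i\ge1$. Fix the set of coordinates in which the low part is taken. Denote these coordinates by $x'$ and the others by $x''$. If all coordinates are low, the average is dominated by the strong maximal function. Otherwise, fix $j=(j_i)$, and let $f_{j,k''}$ be $f$ with only the projections in $x''$ applied. The corresponding part of the average is
\begin{equation}\label{eq-lowhigh}
\iint f_{j,k''}(x'-D_{k'}u,\,x''-D_{k''}z'')\,\phi(u-z')\,d\sigma_B(z)\,du,
\end{equation}
where $\phi$ is a Schwartz function. For $z$ in the relevant ball, we can expand
\[
\phi(u-z')=\sum_mc_m(u)e^{im\cdot z'/L},\qquad|c_m(u)|\lesssim_N(1+|m|)^{-N}(1+|u|)^{-N}.
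\]
Let $M'$ be the strong maximal operator in $x'$. The supremum of the absolute value of \eqref{eq-lowhigh} over $k$ and $B$ is then at most
\[
C\sum_m(1+|m|)^{-N}M'\Big[\Big(\sum_{k''}F_{j,m,k''}^p\Big)^{1/p}\Big](x),
\]
where
\[
F_{j,m,k''}(x):=\sup_{B\in\BB}\Big|\int f_{j,k''}(x',x''-D_{k''}z'')e^{im\cdot z'/L}\,d\sigma_B(z)\Big|.
\]

The last operator acts only in $x''$. Apply \eqref{eq-decay} and Lemma~\ref{lem-weight} to functions $g_1(x')g_2(x'')$, where $g_1$ is a fixed bump function equal to one on a large ball, and restrict the result to $|x'|\le1$. After rescaling, this gives
\[
\|F_{j,m,k''}\|_p\lesssim(1+|m|)^{n+3}\,2^{-\gamma\max_ij_i}\|f_{j,k''}\|_p .
\]
Since $p\ge2$, we have $\sum_{k''}\|f_{j,k''}\|_p^p\lesssim\|f\|_p^p$. The sums in $m$ and $j$ converge, and the proof is complete.
\end{proof}

\section{Necessary conditions}\label{sec-nec}

If $\kappa<1$, then $\mathbb E_\kappa$ contains a neighborhood of the identity. In Theorem~\ref{thm-local} we may assume the same of $\BB$, after a linear change of variables. The next proposition therefore completes the proofs of both theorems.

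\begin{prop}
Let $\BB$ be a compact neighborhood of the identity. If $\cM$ is bounded from $L^p$ to $L^q$, then
\[
\textnormal{(a)}\ p>2,\qquad\textnormal{(b)}\ p>\frac{n+2}{n-1},\qquad\textnormal{(c)}\ (n-1)\Big(1+\frac1q\Big)\ge\frac{n+3}p .
\]
\end{prop}

\begin{proof}
By monotone convergence, the bound extends to nonnegative lower semicontinuous functions. Write $y=(y',y_n)$.

(a) Let $\Sigma:=\{|y|=1,\ y_n=1/2\}$. For small $b\in\R^n$, the ellipsoid
\[
|y|^2-1+(y_n-\tfrac12)\,b\cdot y=0
\]
contains $\Sigma$, and its matrix lies in $\BB$. Its center is $b/4+O(|b|^2)$, so the centers fill a neighborhood $U$ of the origin. Let $\varrho(y):=\operatorname{dist}(y,\Sigma)$, and let $f:=\varrho^{-1}|\log\varrho|^{-1}$ on $\{\varrho<1/10\}$ and $f:=0$ elsewhere. The set $\Sigma$ has codimension two in $\R^n$, so $f\in L^p$ for $p\le2$. It has codimension one in each ellipsoid, so $\cM f=\infty$ on $U$.

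(b) For small $(b,a)\in\R^{n-1}\times\R$, consider the ellipsoid
\begin{equation}\label{eq-family}
|y|^2-1+(1-y_n)\,b\cdot y'+a(1-y_n)^2=0 .
\end{equation}
Its center is $(-b/2,a)+O(|b|^2+a^2)$, so the centers again fill a neighborhood of the origin. Near $(0,1)$, the points of this ellipsoid satisfy $|1-y_n|\lesssim|y'|^2$, and hence
\begin{equation}\label{eq-contact}
\big||y|-1\big|\lesssim|b||y'|^3+|a||y'|^4 .
\end{equation}
Let $f(y):=|y'|^{1-n}\big|\log|y'|\big|^{-1}$ on the set where $0<|y'|<1/10$, $y_n>0$ and $||y|-1|<|y'|^3$, and let $f:=0$ elsewhere. Then $f\in L^p$ for $p\le(n+2)/(n-1)$, while its average over each ellipsoid \eqref{eq-family} is infinite.

(c) Let $\rho$ be small, and restrict \eqref{eq-family} to $|b|\le\varepsilon_0\rho$ and $|a|\le\varepsilon_0$, where $\varepsilon_0$ is a small constant. The centers form a set of measure $\approx\rho^{n-1}$. Let $f$ be the characteristic function of
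\[
\{|y'|<\rho,\ y_n>0,\ ||y|-1|<\rho^4\}.
\]
By \eqref{eq-contact}, $\cM f\gtrsim\rho^{n-1}$ on the set of centers. Boundedness implies $\rho^{(n-1)(1+1/q)}\lesssim\rho^{(n+3)/p}$, and (c) follows on letting $\rho\to0$.
\end{proof}

\end{document}
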